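\documentclass[11pt]{article}

\title{A finite-dimensional proof of the $C^\infty$ closing lemma\\ for area-preserving surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\op}{\operatorname}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\bs}{{\mathbf s}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the $C^\infty$ closing lemma for every rational Hamiltonian isotopy class of area-preserving diffeomorphisms of a closed surface. We also recover the quantitative bounds of Edtmair and Hutchings. The proof uses no Floer homology, Seiberg-Witten theory, or pseudoholomorphic curves. It is a finite-dimensional min-max argument, based on the fact that a high symmetric product of a Riemann surface is a projective bundle over the Jacobian.
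\end{abstract}

\section{Introduction}
\label{sec:intro}

We fix once and for all a closed connected surface $\Sigma$ of genus $g$, carrying an area form $\omega$ of total area $A$. Our subject is the creation of periodic orbits of an area-preserving diffeomorphism $\phi$ of $\Sigma$ by small local Hamiltonian perturbations.

\subsection{The closing lemma}

Let $Y_\phi$ be the mapping torus, obtained from $[0,1]\times\Sigma$ by gluing $(1,x)$ to $(0,\phi(x))$. Write $\Sigma_t$ for its fiber over $t\in S^1=\R/\Z$. The pullback of $\omega$ to $[0,1]\times\Sigma$ descends to a closed $2$-form $\omega_\phi$ on $Y_\phi$.

\begin{definition}
Let $\Phi$ be a Hamiltonian isotopy class of area-preserving diffeomorphisms.
\begin{itemize}
\item $\Phi$ is {\em rational\/} if, for $\phi\in\Phi$, some nonzero real multiple of $[\omega_\phi]\in H^2(Y_\phi;\R)$ is integral.
\item $\Phi$ has the {\em $C^\infty$ closing property\/} if, given $\phi\in\Phi$ and a nonempty open set $\mc U\subset\Sigma$, there are arbitrarily $C^\infty$-small Hamiltonian isotopies supported in $\mc U$ which deform $\phi$ to a map with a periodic point in $\mc U$.
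\end{itemize}
\end{definition}

\begin{theorem}
\label{thm:closing}
(proved in \S\ref{sec:proofs})
Every rational Hamiltonian isotopy class has the $C^\infty$ closing property.
\end{theorem}

This is the main theorem of Edtmair-Hutchings \cite[Thm.\ 1.5]{eh}. They assume in addition a condition on periodic Floer homology (PFH), the ``$U$-cycle property'', which was afterwards shown in \cite{cppz} to hold for all rational classes. Cristofaro-Gardiner, Prasad, and Zhang \cite{cpz} independently proved a closing lemma for rational classes. The $U$-cycle property plays no role below.

\subsection{The quantitative closing lemma}

As in \cite{eh}, call a smooth function $H:[0,1]\times\Sigma\to[0,\infty)$ {\em $(\mc U,a,l)$-admissible\/} if it vanishes for $t$ near $0$ and $1$ and for $x\notin\mc U$, and if $H\ge1$ on $I\times D$ for some interval $I$ of length $l$ and some disk $D\subset\mc U$ of area $a$. Define $X_{H_t}$ by $\omega(X_{H_t},\cdot)=dH_t$. Let $\varphi^\tau_t$ be the isotopy generated by $\tau H$, and put $\phi_{\tau H}=\phi\circ\varphi^\tau_1$.

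\begin{theorem}
\label{thm:quant}
(proved in \S\ref{sec:proofs})
Let $N>g$ be an integer such that $NA^{-1}[\omega_\phi]$ is integral. Let $H$ be $(\mc U,a,l)$-admissible, and suppose that
\[
A/N<\min(a,\delta l).
\]
Then there is $\tau\in[0,\delta]$ such that $\phi_{\tau H}$ has a periodic point in $\mc U$ of period at most $N+g-1$.
\end{theorem}

For $\delta l\le a$, the smallest allowed $N$ gives exactly the bounds of \cite[Thms.\ 1.13, 1.15]{eh} for the sphere and the torus. In every genus the period is $O(\delta^{-1})$, with the same leading constant as in \cite[Thm.\ 7.4]{eh}. We do not discuss the Weyl law of \cite{eh}, which is a statement about PFH itself.

\subsection{Background and outline of the proof}

The idea that a nonnegative perturbation must create a periodic orbit is due to Irie \cite{irie}. Asaoka-Irie \cite{ai} applied it to Hamiltonian diffeomorphisms of surfaces, by way of embedded contact homology. The proofs for general rational classes in \cite{eh,cppz,cpz} rest on the construction of PFH, on its isomorphism with Seiberg-Witten Floer cohomology \cite{lt}, and on computations of the latter.

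Two later proofs avoid PFH in special cases. Edtmair \cite{edtmair} treats Hamiltonian diffeomorphisms using pseudoholomorphic curves, together with Taubes's ``Seiberg-Witten $=$ Gromov'' theorem when $g>0$. For the other rational classes he needs PFH, and he asks for a more elementary argument. Mak-Seyfaddini-Smith \cite{mss} treat $S^2$ using orbifold Floer theory of symmetric products. We know of no earlier proof of Theorem~\ref{thm:closing} without Seiberg-Witten theory; see also the survey \cite{survey}.

Here is the plan. Put $d=N+g-1$. A fixed point of $\op{Sym}^d\phi$ is a union of periodic orbits of period at most $d$, and $\op{Sym}^d\Sigma$ is a $\C P^{N-1}$-bundle over a torus. The map $\op{Sym}^d\phi$ is not smooth, and in \S\ref{sec:smooth} we approximate it uniformly by smooth symplectic maps. In \S\ref{sec:minmax} we show that if action increases along a loop of such systems, then a certain characteristic number of the loop is nonnegative. In \S\ref{sec:pencil} we use a pencil of hyperplanes to build a loop with characteristic number $A/N-\varrho$, where $\varrho$ is the area of a disk in $\mc U$. If no periodic orbit enters $\mc U$, then action is almost nondecreasing along this loop. For $\varrho>A/N$ this is a contradiction, as we explain in \S\ref{sec:proofs}.

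Several ideas are borrowed. The threshold $A/N$ and the choice of class \eqref{eqn:L} come from \cite{eh}, and \S\ref{sec:pencil} plays the part of their ball packing lemma. Salamon \cite{salamon} proposed symplectic maps of symmetric products as a model for the Seiberg-Witten theory of a mapping torus. Perutz \cite{perutz}, following Varouchas, smoothed the product form on $\op{Sym}^d\Sigma$ by a different method. The min-max descends from Conley-Zehnder \cite{cz} for tori, Fortune \cite{fortune} and Givental \cite{givental} for projective spaces, Oh \cite{oh} for their products, and Viterbo \cite{viterbo}. The characteristic number is a version of Polterovich's mixed action-Maslov invariant \cite{polterovich}. The use of a loop in place of the hyperplane class is suggested by Seidel's work \cite{seidel}. Gluing K\"ahler potentials by a regularized maximum is a standard technique; compare \cite{wn}.

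None of these works is needed for the proof. Beyond textbook material (Riemann-Roch, Abel's theorem, Hodge theory, perturbation of eigenvalues, the Leray spectral sequence), we use two classical facts. First, a smooth family of Riemann surfaces has local holomorphic coordinates depending smoothly on the parameter \cite{ab}. Second, if $\mc L$ is a line bundle on a family $\pi$ of closed Riemann surfaces with vertical tangent bundle $T^v$, then the index of the fiberwise $\bar\partial$ operators on $\mc L$ has Chern character $\pi_*(\op{ch}(\mc L)\op{Td}(T^v))$ \cite{as}.

\section{Smoothing the symmetric product}
\label{sec:smooth}

Fix $\phi,N,H,\delta$ as in Theorem~\ref{thm:quant}. Write $Y=Y_\phi$ and $d=N+g-1$. Dividing $\omega$, $a$ and $\delta$ by $A$, we assume that $A=1$. Note that $N\ge2$ and $d\ge 2g$. The kernel of the closed form
\[
\omega_\tau=\omega_\phi+\tau\,dH\wedge dt
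\]
on $Y$ is spanned by $R_\tau=\partial_t+\tau X_{H_t}$, whose return map is $\phi_{\tau H}$.

We use $d^c=(\partial-\bar\partial)/4\pi i$, so that $dd^c\log|z|^2$ is the unit point mass. Fix a smooth nondecreasing function $q:\R\to[0,1]$ which vanishes on $(-\infty,-1]$ and satisfies $q(y)+q(-y)=1$. Set
\[
Q(y)=\int_{-\infty}^yq,\qquad x\vee y=y+Q(x-y).
\]
The {\em regularized maximum\/} $x\vee y$ is at least $\max(x,y)$, with equality when $|x-y|\ge1$. It is smooth, convex, and nondecreasing in each variable, so it preserves plurisubharmonic (psh) functions.

\subsection{Symmetric products as projective bundles}

Choose a smooth family of complex structures on the surfaces $\Sigma_t$, compatible with the orientation, and a section $\gamma$ of $Y\to S^1$. The first Chern class $c_v$ of the vertical tangent bundle is divisible by $2$, because $TY$ is trivial. So there is a Hermitian line bundle $L\to Y$ with
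\begin{equation}
\label{eqn:L}
c_1(L)=N[\omega_\phi]-c_v/2\in H^2(Y;\R).
\end{equation}
This is the only place where rationality is used. The degree of $L$ on $\Sigma_t$ is $d$. Choose a unitary connection $\nabla^L$ on $L$.

The spaces $H^1(\Sigma_t;\R)$ form a flat vector bundle $\widetilde{\mc J}\to S^1$, whose elements we view as harmonic $1$-forms $b$. Give each fiber the complex structure $J$ for which $b\mapsto b^{0,1}$ is complex linear. Let $\theta$ be the intersection form, with the sign for which $\theta(b,Jb)>0$. Dividing by the integer lattice gives the bundle of Jacobians $\mc J\to S^1$. Using the flat structure, we regard $\theta$ as a closed $2$-form on $\mc J$. A parallel section $b$ of the lattice determines a torus
\[
T_b:(\R/\Z)^2\longrightarrow\mc J,\qquad (r,t)\longmapsto r\,b(t).
\]

Let $L_b$ be $L|_{\Sigma_t}$ with the holomorphic structure given by $\nabla^L+2\pi ib$. When $b-b'$ is integral, identify $L_b$ with $L_{b'}$ by the unitary gauge transformation which relates the connections and equals $1$ at $\gamma(t)$. This yields a Hermitian line bundle $\mc L$ on $\mc J\times_{S^1}Y$. By Riemann-Roch, the spaces $H^0(L_b)$ form a vector bundle $E\to\mc J$ of rank $N$, whose restriction $E_t\to\mc J_t$ is holomorphic. Since $d\ge2g$, no $L_b$ has a base point. Let
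\[
M=\PP(E)
\]
be the bundle of lines in $E$, and let $h=c_1(\mc O(1))$. By Abel's theorem, taking zeros identifies the fiber $M_t$ of $M\to S^1$ with $\op{Sym}^d\Sigma_t$. We accordingly treat points $\bx\in M$ as divisors.

Locally on $E_t$, each evaluation $s\mapsto s(x)\in L_x$ is holomorphic. The holomorphic map $(b,[s])\mapsto[s]\in\PP(L^2(\Sigma_t,L))$ is an immersion, because $2\pi ib^{0,1}=-\bar\partial s/s$. Thus $\log|s(x)|^2$ is psh on $E_t$, and if $\|s\|$ is the $L^2$ norm, then $dd^c\log\|s\|^2$ is a K\"ahler form on $M_t$.

\subsection{The smoothed forms}

Let $\pi:Z=M\times_{S^1}Y\to M$ be the projection. The Hermitian line bundle $\mc O(1)\otimes\mc L\to Z$ has a tautological section $\bs$, with $|\bs|([s],x)=|s(x)|/\|s\|$. Choose a unitary connection on this bundle which restricts to the Chern connection on each $M_t\times\Sigma_t$, and let $F$ be its Chern form. Away from the zeros of $\bs$ put $\alpha=\nabla\bs/\bs$. Then $d\log|\bs|^2=2\op{Re}\alpha$ and $d\op{Im}\alpha=-2\pi F$, and $\alpha$ has type $(1,0)$ on $M_t\times\Sigma_t$.

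Given $\epsilon>0$, evaluate $q$ and $q'$ at $\log(|\bs|^2/\epsilon)$, and define a smooth closed form on $Z$ by
\begin{equation}
\label{eqn:Theta}
\Theta=F+\frac1{2\pi}d(q\op{Im}\alpha)=(1-q)F+\frac{q'}{\pi}\op{Re}\alpha\wedge\op{Im}\alpha.
\end{equation}
Integrating over the fibers of $\pi$, define
\[
\Omega_\tau=\pi_*(\Theta\wedge\omega_\tau),\qquad \widehat f=\pi_*(f\Theta).
\]
Here $f$ is a function on $Y$, or on $[0,1]\times\Sigma$ if we cut $M$ along $M_0$. The forms $\Omega_\tau$ on $M$ are closed, and
\begin{equation}
\label{eqn:ham}
\Omega_\tau=\Omega_0+d(\tau\widehat H\,dt).
\end{equation}

For $v\in TM$ let $\widetilde v=(v,dt(v)R_\tau)\in TZ$. This lift lies in the kernel of $\omega_\tau$, so $\Omega_\tau(v,w)=\int_{\Sigma_t}\Theta(\widetilde v,\widetilde w)\,\omega$. At each point of $M$ define a number, a seminorm, and a nonnegative measure on $\Sigma_t$ by
\[
e=\int_{\Sigma_t}(1-q)\omega,\qquad
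\|v\|_\epsilon^2=\frac1\pi\int_{\Sigma_t}q'|\alpha(\widetilde v)|^2\omega,\qquad
\mu=\frac{q'}\pi\op{Re}\alpha\wedge\op{Im}\alpha\Big|_{\Sigma_t}.
\]
We have $e>0$, since every section has a zero. Fix a Riemannian metric $|\cdot|$ on $M$. By \eqref{eqn:Theta} there is $C$, independent of $\epsilon$ and of $\tau\in[0,\delta]$, such that
\begin{align}
\label{eqn:upper}
|\Omega_\tau(v,w)|&\le\|v\|_\epsilon\|w\|_\epsilon+Ce|v||w| &&(v,w\in TM),\\
\label{eqn:lower}
\Omega_\tau(v,Jv)&\ge\|v\|_\epsilon^2+C^{-1}e|v|^2 &&(v\in TM_t).
\end{align}

\begin{lemma}
\label{lem:basic}
\begin{description}
\item{(a)} The restriction of $\Omega_\tau$ to $M_t$ is K\"ahler. Its pullback to $E_t\setminus0$ is $dd^c\Psi$, where
\begin{equation}
\label{eqn:Psi}
\Psi(s)=\int_{\Sigma_t}\big(\log|s(x)|^2\vee\log(\epsilon\|s\|^2)\big)\,\omega.
\end{equation}
\item{(b)} If $\epsilon\to0$ and $\bx_\epsilon\to\bx$ in $M$, then at $\bx_\epsilon$ the support of $\Theta$ shrinks to $\bx$, $e\to0$, and $\mu$ converges weakly to $\bx$. In particular $\widehat f(\bx)\to\sum_{x\in\bx}f(x)$ uniformly on $M$.
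\item{(c)} The class $[\Omega_0]-h-c_1(E)/N$ is pulled back from a class on $\mc J$ which vanishes on every torus $T_b$.
\end{description}
\end{lemma}

\begin{proof}
(a) On $M_t\times\{x\}$ we have $\Theta=dd^c\big(\log\|s\|^2+Q(\log(|\bs|^2/\epsilon))\big)$. Integrate over $x$, and use \eqref{eqn:lower} for positivity.

(b) The first two claims hold because $q=1$ where $|\bs|^2\ge3\epsilon$. So the term $(1-q)F$ contributes nothing in the limit. By Stokes's theorem and the argument principle, the integral of $\Theta$ over a small disk around a point of $\bx$ is eventually the multiplicity of that point. As $\mu\ge0$, the rest follows.

(c) Write $c_1(\mc L)=c_1(L)+c'$. Products of two degree $2$ classes from $Y$ vanish. Hence $[\Omega_0]=h+\pi_*(c'[\omega_\phi])$, while the index theorem and \eqref{eqn:L} give
\[
c_1(E)=\tfrac12\pi_*\big((c_1(\mc L)+c_v/2)^2\big)=N\pi_*(c'[\omega_\phi])+\tfrac12\pi_*(c'^2).
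\]
The class in question is therefore $-\pi_*(c'^2)/2N$. The family of surfaces over $T_b$ is $(\R/\Z)\times Y$, and $c'$ vanishes on $\{0\}\times Y$. So $c'$ is divisible by $[dr]$ there, and $c'^2=0$.
\end{proof}

\subsection{Convergence of closed orbits}

Suppose that a closed $2$-form on $M$ is nondegenerate on each $M_t$. A {\em closed orbit\/} of this form is a section $z$ of $M\to S^1$ tangent to its kernel.

\begin{proposition}
\label{prop:orbits}
Suppose that no map $\phi_{\tau H}$ with $\tau\in[0,\delta]$ has a periodic point in $\mc U$ of period at most $d$. Then $\int_z\widehat H\,dt\to0$ as $\epsilon\to0$, uniformly over $\tau\in[0,\delta]$ and closed orbits $z$ of $\Omega_\tau$.
\end{proposition}

\begin{proof}
Let $X$ be the vector field in the kernel of $\Omega_\tau$ with $dt(X)=1$.

{\em Step 1.} We show that
\begin{equation}
\label{eqn:slow}
\|X\|_\epsilon^2+e|X|^2\longrightarrow0\quad\text{uniformly on }[0,\delta]\times M.
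\end{equation}
By compactness it suffices to consider a sequence $\epsilon\to0$, $\tau_\epsilon\to\tau$, $\bx_\epsilon\to\bx\in M_{t_0}$. Near each point of $\bx$ choose a smooth, fiberwise holomorphic coordinate $\zeta$ on $Y$. After subtracting a multiple of $t-t_0$, we have $d\zeta(R_\tau)=0$ at that point. A divisor close to $\bx$ is given in each of these charts by a monic polynomial $P(\zeta)$. The coefficients of these polynomials, together with $t$, are coordinates on $M$ near $\bx$. Let $X_0=\partial_t$ in these coordinates.

In each chart, $\bs$ is $P(\zeta)$ times a smooth nonvanishing section. Thus $\alpha=dP/P+O(1)$, and at $(\tau_\epsilon,\bx_\epsilon)$ we get
\[
\alpha(\widetilde X_0)=\alpha(\partial_{\op{Re}\zeta})\,d\zeta(R_{\tau_\epsilon})+O(1).
\]
So $\|X_0\|_\epsilon^2$ is bounded by a constant times the sum of $\int|d\zeta(R_{\tau_\epsilon})|^2\mu$ and the area of the support of $q'$. Both tend to zero by Lemma~\ref{lem:basic}(b).

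The vector $v=X-X_0$ is tangent to $M_t$, and $\|Jv\|_\epsilon=\|v\|_\epsilon$. By \eqref{eqn:upper} and \eqref{eqn:lower},
\[
\|v\|_\epsilon^2+C^{-1}e|v|^2\le\Omega_{\tau_\epsilon}(v,Jv)=-\Omega_{\tau_\epsilon}(X_0,Jv)\le\|X_0\|_\epsilon\|v\|_\epsilon+C'e|v|.
\]
Hence $\|v\|_\epsilon^2+e|v|^2=O(\|X_0\|_\epsilon^2+e)$, which proves \eqref{eqn:slow}.

{\em Step 2.} Given $f_0\in C^\infty(\Sigma)$, put $f(t,x)=f_0((\varphi_t^\tau)^{-1}x)$, so that $df(R_\tau)=0$. By \eqref{eqn:Theta}, Cauchy-Schwarz, and \eqref{eqn:slow},
\[
|d\widehat f(X)|=\left|\int_{\Sigma_t}df\wedge\iota_{\widetilde X}\Theta\right|\le C\big(e|X|+\|X\|_\epsilon\,\mu(\Sigma_t)^{1/2}\big)\longrightarrow0
\]
uniformly. Now let $z_\epsilon$ be closed orbits of $\Omega_{\tau_\epsilon}$, with $\epsilon\to0$. Pass to a subsequence with $\tau_\epsilon\to\tau$ and $z_\epsilon(0)\to\bx$. Since $f_0$ is arbitrary, the last estimate and Lemma~\ref{lem:basic}(b) show that $z_\epsilon(t)\to\varphi_t^\tau(\bx)$ uniformly in $t\in[0,1]$. In particular $\phi_{\tau H}(\bx)=\bx$. The points of $\bx$ are then periodic with period at most $d$, so they lie outside $\mc U$. Outside $\mc U$ both $H$ and $dH$ vanish, since $H\ge 0$. Thus $H$ vanishes along $\varphi_t^\tau(\bx)$, and $\int_{z_\epsilon}\widehat H\,dt\to0$ by Lemma~\ref{lem:basic}(b).
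\end{proof}

\section{A min-max inequality for loops}
\label{sec:minmax}

We next consider loops of systems like those above, with a parameter $\sigma\in\R/\Z$. Let $\mc B=(\R/\Z)\times\mc J$, and let $T\subset\mc B$ be the zero section, oriented by $d\sigma\wedge dt$. We place the tori $T_b$ at $\sigma=0$. Let $\mc E\to\mc B$ be a complex vector bundle of rank $N$, with a smoothly varying holomorphic structure over each $\{\sigma\}\times\mc J_t$. Put $\mc X=\PP(\mc E)$. By {\em fibers\/} we mean the projective spaces. By {\em slices\/} we mean the complex $d$-manifolds in $\mc X$ on which $(\sigma,t)$ is constant.

Let $\Omega$ be a closed $2$-form on $\mc X$ which is K\"ahler on the slices and gives area $1$ to lines in the fibers. Define $\Delta\in H^2(\mc B;\R)$ by
\begin{equation}
\label{eqn:Delta}
[\Omega]=h+c_1(\mc E)/N+\Delta.
\end{equation}
Closed orbits are defined as before, for each fixed $\sigma$. For a closed orbit $z$ put
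\[
k(z)=\int_0^1\Omega(\partial_\sigma,\dot z)\,dt,
\]
using any lift of $\partial_\sigma$ to $\mc X$. This is the derivative of the action with respect to $\sigma$.

\begin{proposition}
\label{prop:minmax}
Suppose that $\Delta$ vanishes on every $T_b$, and that $k(z)>0$ for every closed orbit $z$. Then $\langle\Delta,T\rangle\ge0$.
\end{proposition}

\begin{proof}
We will construct a min-max value of the action which is nondecreasing in $\sigma$, and compare it with the eigenvalues of a linear problem. There are six steps.

{\em Step 1: A homotopy to a linear system.}
Choose a Hermitian metric and a unitary connection $\nabla$ on $\mc E$. On $\mc E\setminus0$ define the $1$-form $\psi_\nabla=\op{Im}\langle\nabla s,s\rangle/(2\pi|s|^2)$. Its differential descends to $\mc X$ and represents $h$. So
\[
\Omega=d\psi_\nabla+\varpi+d\vartheta,
\]
where $\varpi$ is a closed $2$-form on $\mc B$ and $\vartheta$ is a $1$-form on $\mc X$. The $dd^c$-lemma gives a smooth function $K>0$ on $\mc E\setminus0$, with $K(\lambda s)=|\lambda|^2K(s)$, such that $\Omega=dd^c\log K$ on each fiber. The fibers are simply connected. So after changing $\vartheta$ by an exact form, $\vartheta=d^c\log(K/|s|^2)$ on each fiber. For $u\in[0,1]$ put
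\[
K_u=K^u|s|^{2-2u},\qquad \widetilde\Omega=d\psi_\nabla+\varpi+d(u\vartheta).
\]
The closed form $\widetilde\Omega$ on $[0,1]\times\mc X$ restricts to the K\"ahler form $dd^c\log K_u$ on each fiber.

{\em Step 2: Finitely many modes in the base.}
The elliptic operator $\mc D=-J\,d/dt$ on sections of $\widetilde{\mc J}$ is self-adjoint for the inner product $\int\theta(b,Jb')\,dt$. Let
\[
W=W_-\oplus W_0\oplus W_+
\]
be the sum of its eigenspaces with eigenvalue in $[-\ell,\ell]$, split according to sign. Write $b=b_-+b_0+b_+$. The space $W_0$ consists of the parallel sections, and the integral ones form a full lattice $\Lambda\subset W_0$.

Let $\mc P=[0,1]\times\R\times W$. A {\em fiberwise orbit\/} over $p=(u,\sigma,b)\in\mc P$ is a loop $z$ in $\{u\}\times\mc X$ which covers $t\mapsto(\sigma,b(t))$ and satisfies $\widetilde\Omega(v,\dot z)=0$ for all $v$ tangent to the fibers. This is an ODE for $z$, so the fiberwise orbits over a compact subset of $\mc P$ form a compact set. A fiberwise orbit determines a covector $\xi=(\xi_u,\xi_\sigma,\xi_W)$ at $p$, namely
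\[
\xi(p')=\int_0^1\widetilde\Omega(p',\dot z)\,dt,
\]
where the variation $p'$ is lifted in any way to a vector field along $z$. These notions are invariant under translation of $(\sigma,b)$ by $\Z\times\Lambda$.

We claim that for suitable $\ell$, $R$ and $C_1$, every fiberwise orbit satisfies:
\begin{description}
\item{(a)} $\xi_W(\mc Db)>0$, if $u=1$ and $\max(|b_-|,|b_+|)\ge R$.
\item{(b)} $\xi_\sigma+C_1|\xi_W|>0$, if $u=1$ and $|b_\pm|\le R+2$.
\item{(c)} $|\xi_u|<C_1$, if $|b_\pm|\le R+2$.
\end{description}

To see this, lift $\partial_t$ to $\mc B$ by the flat structure, and then to a vector field $X_0$ on $\mc X$. Write $\dot z=X_0+v$. Then $v$ is tangent to the slices and projects to $\dot b$, so $-Jv$ lifts $\mc Db$. For $u=1$ we obtain
\begin{equation}
\label{eqn:coercive}
\xi_W(\mc Db)=\int_0^1\Omega(-Jv,X_0+v)\,dt\ge C^{-1}\|v\|_{L^2}^2-C,
\end{equation}
with $C$ independent of $\ell$. Since $|b_\pm|\le C'\|\dot b\|_{L^2}$, this gives (a).

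Next, if $\ell$ is large, then $u=1$ and $\xi_W=0$ imply $\xi_\sigma>0$. Otherwise take counterexamples $z_\ell$ with $\ell\to\infty$. By \eqref{eqn:coercive} they are bounded in $H^1$, so a subsequence converges uniformly and weakly in $H^1$ to a loop $z$. In the limit, $\int\Omega(v,\dot z)\,dt=0$ whenever $v$ is tangent to the fibers or lifts an eigenvector of $\mc D$. Such $v$ span a dense set of vector fields along $z$ tangent to the slices. So $z$ is a closed orbit, and $k(z)=\lim\xi_\sigma\le0$, contrary to hypothesis.

Fix such an $\ell$. The set $\{|b_\pm|\le R+2\}\subset\mc P$ is compact modulo $\Z\times\Lambda$, so (b) and (c) hold for large $C_1$.

{\em Step 3: Finitely many modes in the fiber.}
Pull everything back to $\mc P\times S^1$ by $(u,\sigma,b,t)\mapsto(\sigma,b(t))$. This space is homotopy equivalent to a circle, so we can fix a unitary trivialization of $\mc E$ and a primitive $\varpi_1$ of $\varpi$ on it. On $\mc P\times S^1\times(\C^N\setminus0)$ put
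\[
\psi=\psi_\nabla+\varpi_1+u\vartheta,\qquad\beta=K_u\psi.
\]
Then $d\psi=\widetilde\Omega$. On each copy of $\C^N\setminus0$ we have $\psi=d^c\log K_u$ and $d\beta=dd^cK_u>0$. The coefficients of $\beta$ are homogeneous in $s$ of degree $1$ or $2$. So $\beta$ extends by zero to a locally Lipschitz form across $s=0$.

Let $V_n$ be the space of loops $s(t)=\sum_{|j|\le n}s_je^{2\pi ijt}$ in $\C^N$. Define
\[
\mc A_n:\mc P\times\PP(V_n)\longrightarrow\R,\qquad
\mc A_n(p,[s])=\frac{\int_0^1\beta(\partial_t+\dot s)\,dt}{\int_0^1K_u\,dt}.
\]
A nonzero $s\in V_n$ has finitely many zeros, so $\mc A_n$ is $C^1$ by dominated convergence. At a point where $\mc A_n=\lambda$, its derivative along a variation $v$ of $(p,s)$ is
\begin{equation}
\label{eqn:variation}
\int_0^1\big(d\beta(v,\partial_t+\dot s)-\lambda\,dK_u(v)\big)\,dt\ \Big/\int_0^1K_u\,dt.
\end{equation}
We claim:
\begin{description}
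\item{(*)} Suppose that $n\to\infty$, that $p_n\to p$, and that $[s_n]$ are critical points of $\mc A_n(p_n,\cdot)$ with bounded values $\lambda_n$. Then along a subsequence, $\partial_p\mc A_n(p_n,[s_n])$ converges to the covector $\xi$ of a fiberwise orbit over $p$.
\end{description}

Normalize $\|s_n\|_{L^2}=1$. Taking $v=-i\dot s_n\in V_n$ in \eqref{eqn:variation} gives $\|\dot s_n\|_{L^2}^2\le C\|\dot s_n\|_{L^2}$. So along a subsequence $\lambda_n\to\lambda$, and $s_n\to s\not\equiv0$ uniformly and weakly in $H^1$. Now take for $v$ the Fourier truncations of a smooth function supported in $\{s\ne0\}$, and pass to the limit. Writing $w=\partial_t+\dot s$, we find that almost everywhere on $\{s\neq0\}$, for all $v\in\C^N$,
\[
dK_u(v)\big(\psi(w)-\lambda\big)-\psi(v)\,dK_u(w)+K_u\,\widetilde\Omega(v,w)=0.
\]
The choice $v=s$ gives $\psi(w)=\lambda$, and the choice $v=is$ gives $dK_u(w)=0$. Thus $K_u$ is locally constant along $s$ where $s\ne0$. By continuity $s$ never vanishes. The remaining term says that $[s]$ is a fiberwise orbit. Finally, for a variation $p'$ of $p$, the expression \eqref{eqn:variation} converges, and the same two identities reduce its limit to $\xi(p')$. This proves (*).

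{\em Step 4: The min-max.}
Fix a positive integer $m$, and restrict to $\sigma\in[-m,0]$. Choose a smooth map $b\mapsto\bar b$ of $W$ with bounded derivative, acting radially on each of the three summands, which is the identity on the box
\begin{equation}
\label{eqn:box}
\{|b_\pm|\le R+1,\ |b_0|\le C_1m+2\}
\end{equation}
and has bounded image contained in $\{|b_\pm|\le R+2\}$. Choose a smooth convex function $f$ with $f=0$ on $(-\infty,0]$, $f'>0$ on $(0,\infty)$, and $f'=1$ on $[1,\infty)$. For $\nu>0$ define
\begin{align*}
\rho_\sigma(b)&=\nu\big(f(|b_+|-R)-f(|b_-|-R)+f(|b_0|-1+C_1\sigma)\big),\\
\mc F_{u,\sigma}(b,[s])&=\mc A_n(u,\sigma,\bar b,[s])+\rho_\sigma(b).
\end{align*}
The last term of $\rho_\sigma$ confines $b_0$ to a ball which shrinks at speed $C_1$.

For fixed $m$ and $n$, the first term of $\mc F$ has derivative bounded by a constant $C_{m,n}$. If $\nu>C_{m,n}$, then $|d\mc F|$ is bounded away from zero outside a compact subset of $W\times\PP(V_n)$. At a critical point, each of the three arguments $x$ of $f$ satisfies $\nu f'(x)\le C_{m,n}$, and hence $\nu f(x)\le C_{m,n}\max(x,0)$. We can therefore choose $\nu$, depending on $m$ and $n$, so large that every critical point has $|\rho_\sigma|\le1$ and has $b$ in the interior of \eqref{eqn:box}.

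Let $V_n^-\subset V_n$ be the span of the modes $j\le0$. Define
\[
c(u,\sigma)=\inf_S\max_S\mc F_{u,\sigma},
\]
where $S$ ranges over the images of $S_0=W_-\times\PP(V_n^-)$ under compactly supported isotopies of $W\times\PP(V_n)$. Put $r=\dim_\C\PP(V_n^-)$. A generic $S$ meets $\{b_-=0\}$ in a closed manifold cobordant to $\PP(V_n^-)$. So the $r$th power of the hyperplane class of $\PP(V_n)$ is nonzero on this intersection. As $\rho_\sigma\ge0$ there, $c$ is finite. It is continuous, since $\partial_u\mc F$ and $\partial_\sigma\mc F$ are bounded.

The usual deformation argument gives the following, where $x$ is one of the variables $u,\sigma$ and the other is held fixed:
\begin{description}
\item{(**)} Suppose that for $x$ in some interval, $\partial_x\mc F>C$ (respectively $<C$) at all critical points of value $c$. Then $c-Cx$ is nondecreasing (respectively nonincreasing) on that interval.
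\end{description}
Indeed, in the first case, work near a given $x$ and add to $\partial_x$ a large multiple of a bounded pseudo-gradient of $\mc F$. Along the resulting vector field, $\mc F-Cx$ increases near the min-max level. So flowing a nearly optimal $S$ backwards does not increase the maximum of $\mc F-Cx$. The flow can be cut off outside a compact set, because $\mc F\to-\infty$ at infinity in $S$. For the second case replace $x$ by $-x$.

{\em Step 5: The linear system.}
We show that there are a constant $C_2$ and a continuous function $C_3$, both independent of $m$, $n$ and $\nu$, such that
\begin{equation}
\label{eqn:linear}
\sigma\langle\Delta,T\rangle-C_2\le c(0,\sigma)\le C_3(\sigma)
\end{equation}
whenever $n$ is sufficiently large in terms of $m$.

In our trivialization write $\nabla+2\pi i\varpi_1=d+2\pi iB$, where $B$ is a $1$-form with values in Hermitian matrices. Let $B_p(t)=B(\partial_t)$. When $u=0$, the function $\mc A_n(p,\cdot)$ is the Rayleigh quotient on $V_n$ of the operator
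\[
D_p=\frac1{2\pi i}\frac d{dt}+B_p(t).
\]
On $\PP(V_n^-)$ this quotient is at most $\max_t|B_p(t)|$, and $\rho_\sigma\le0$ on $S_0$. This gives the upper bound.

For the lower bound, put $y(p)=N^{-1}\int_0^1\op{tr}B_p\,dt$. The form $N^{-1}d\op{tr}B$ is the pullback of $\varpi-c_1(\mc E,\nabla)/N$, which represents $\Delta$. By Stokes's theorem, $y$ increases by $\langle\Delta,T\rangle$ when $\sigma$ increases by $1$. It increases by $\langle\Delta,T_b\rangle=0$ under translation by $b\in\Lambda$. Hence
\begin{equation}
\label{eqn:drift}
y(p)-\sigma\langle\Delta,T\rangle\ \text{ is bounded on }\{u=0,\ |b_\pm|\le R+2\}.
\end{equation}

Number the eigenvalues $\lambda_j$ of $D_p$, $j\in\Z$, in nondecreasing order, by continuation from $\lambda_j=\lceil j/N\rceil$ along the segment from $0$ to $B_p$. A number $\lambda$ is an eigenvalue exactly when $e^{-2\pi i\lambda}$ is an eigenvalue of the monodromy of $\dot s=-2\pi iB_ps$, with the same multiplicity. This monodromy has determinant $e^{-2\pi iNy(p)}$. Thus $\lambda_{j+N}=\lambda_j+1$, and $\lambda_{1-N}+\cdots+\lambda_0=Ny(p)$, first modulo $\Z$ and then exactly by continuity. With $j_0=\dim W$, it follows that $\lambda_{-j_0}\ge y(p)-j_0$.

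Let $\Pi_n$ be the orthogonal projection to $V_n$. Replacing $B_p$ by $\Pi_nB_p\Pi_n$ gives operators which converge to $D_p$ in the norm resolvent sense, because $\Pi_n\to1$ strongly and the resolvent is compact. The convergence is uniform along the above segments, for $p$ in a compact set. So each numbered eigenvalue converges uniformly. For large $n$, the eigenvalue numbered $-j_0$ is the $(r+1-j_0)$th smallest eigenvalue of $\Pi_nD_p|_{V_n}$. By \eqref{eqn:drift}, we can thus choose $C_2$ so that, for large $n$ and all $p=(0,\sigma,\bar b)$, at most $r-j_0$ eigenvalues of $\Pi_nD_p|_{V_n}$ are less than or equal to $\lambda:=\sigma\langle\Delta,T\rangle-C_2$.

Each set $\{\mc A_n(p,\cdot)\le\lambda\}$ is then empty or deformation retracts onto a projective space of complex dimension less than $r-j_0$. Consider the union of these sets over a closed ball in $W_0\oplus W_+$. By the Leray spectral sequence of the projection to the ball, its \v Cech cohomology vanishes in degrees above $2(r-j_0-1)+j_0$, and so in degree $2r$. This union therefore cannot contain $S\cap\{b_-=0\}$, for generic $S$. Hence $\max_S\mc F_{0,\sigma}\ge\lambda$, which proves \eqref{eqn:linear}.

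{\em Step 6: Conclusion.}
By \eqref{eqn:linear}, $|c(0,\sigma)|\le C_4$ on $[-m,0]$, where $C_4$ does not depend on $n$ or $\nu$. By (*), if $n$ is large, then (a)--(c) hold with $\partial_p\mc A_n$ in place of $\xi$, at all critical points of $\mc A_n(p,\cdot)$ with $b$ in \eqref{eqn:box} and $|\mc A_n|\le C_4+C_1+2$. Fix such an $n$, and choose $\nu$ as in Step 4. Then (a)--(c) apply at every critical point of $\mc F$ with $|\mc F|\le C_4+C_1+1$.

By (c) and (**), the function $c(\cdot,\sigma)$ is $C_1$-Lipschitz as long as it stays in this range. So it never leaves the range, and
\begin{equation}
\label{eqn:compare}
|c(1,\sigma)-c(0,\sigma)|\le C_1.
\end{equation}
Now consider a critical point of $\mc F_{1,\sigma}$ with value $c(1,\sigma)$. There $\partial_b\mc A_n=-d\rho_\sigma$. The signs in the definition of $\rho_\sigma$ give $d\rho_\sigma(\mc Db)\ge0$, so (a) forces $|b_\pm|<R$. Only the last term of $\rho_\sigma$ is then active, whence $\partial_\sigma\rho_\sigma=C_1|d\rho_\sigma|$. By (b),
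\[
\partial_\sigma\mc F=\partial_\sigma\mc A_n+C_1|\partial_b\mc A_n|>0.
\]
So $c(1,-m)\le c(1,0)$ by (**). Together with \eqref{eqn:linear} and \eqref{eqn:compare}, this gives
\[
-m\langle\Delta,T\rangle\le 2C_1+C_2+C_3(0).
\]
The right side is independent of $m$. Let $m\to\infty$.
\end{proof}

\section{The pencil lemma}
\label{sec:pencil}

Let $I\subset(0,1)$ be a closed interval. Let $D'\subset\Sigma$ be a smooth closed disk of area $\varrho<1$, identified symplectically with a round disk in $\C$, and let $x_0$ be its center. Over a neighborhood of $I$, we make all of the choices in \S\ref{sec:smooth} independent of $t$. We also arrange there that $\gamma(t)=x_0$, that the complex structure is standard on $D'$, and that $\nabla^L$ is flat on $D'$. Write $E_*$ and $M_*$ for $E_t$ and $M_t$ when $t\in I$. After identifying $L_{x_0}$ with $\C$, the map $s\mapsto s(x_0)$ is a holomorphic function on $E_*$, linear and nonzero on each fiber.

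Let $\chi:M_*\to[0,1]$ be a smooth function which equals $1$ on an open set $O$ containing all divisors that meet $D'$. Let $\chi_1(t)$ be a smooth function supported in the interior of $I$, with integral $\varrho$. Then $\chi_1\chi$ is a function on $M$.

\begin{lemma}
\label{lem:pencil}
For all sufficiently small $\epsilon$ the following holds. Let $\{G_\sigma\}_{\sigma\in[1/2,1]}$ be a smooth path of functions on $M$ from $\chi_1\chi$ to $0$, constant near its endpoints. Let $\eta>0$, and suppose that
\[
\int_z\partial_\sigma G_\sigma\,dt>-\eta
\]
for every $\sigma$ and every closed orbit $z$ of $\Omega_0+d(G_\sigma dt)$. Then $\varrho\le1/N+\eta$.
\end{lemma}

\begin{proof}
We complete the path to a loop and apply Proposition~\ref{prop:minmax}.

{\em Step 1: A potential.}
Define $\Psi'$ on $E_*\setminus0$ by \eqref{eqn:Psi}, but integrating only over $\Sigma\setminus D'$. It is smooth and psh. For $[s]$ near the compact set $M_*\setminus O$, the ratio $|s(x)|/\|s\|$ is bounded below on $D'$, and $\log|s|^2$ is harmonic on $D'$. So for small $\epsilon$, the mean value property gives
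\begin{equation}
\label{eqn:mean}
\Psi(s)=\Psi'(s)+\varrho\log|s(x_0)|^2\qquad\text{near }M_*\setminus O.
\end{equation}
For $(s,w)\in(E_*\oplus\C)\setminus0$ and a large constant $C$, put
\[
\Xi(s,w)=\Big(\Psi(s)\vee\big(\Psi'(s)+\varrho\log|w|^2\big)\Big)\vee\big(\log|w|^2-C\big).
\]
This equals $\Psi(s)$ near $w=0$ and $\log|w|^2-C$ near $s=0$, so it is smooth and psh. Scaling $(s,w)$ by $\lambda$ adds $\log|\lambda|^2$ to it. Thus $dd^c\Xi$ is a semipositive $(1,1)$-form on $\PP(E_*\oplus\C)$ giving area $1$ to lines.

We will restrict $\Xi$ to the pencil of hyperplanes
\[
\mc E_\zeta=\{(s,w)\in E_*\oplus\C\mid s(x_0)=\zeta w\},\qquad\zeta\in\C.
\]
These are subbundles of rank $N$. For $\zeta\ne0$ we identify $\mc E_\zeta$ with $E_*$ by $(s,w)\mapsto s$. There is $r_1$ such that $\Xi=\Psi$ for $|\zeta|\ge r_1$. Put $r_0=e^{-1/\varrho}$, and take $C$ so large that the third entry of $\Xi$ has no effect for $|\zeta|\ge r_0/2$. By \eqref{eqn:mean},
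\begin{equation}
\label{eqn:split}
dd^c\Xi=dd^c\Psi+\nu\qquad\text{near }\{|\zeta|\ge r_0,\ [s]\notin O\},
\end{equation}
where $\nu=dd^cQ(-\varrho\log|\zeta|^2)$. The form $\nu$ on $\C\setminus0$ is nonnegative, is compactly supported in $\{|\zeta|>r_0\}$, and has integral $\varrho$. We extend it by zero to $\C$.

{\em Step 2: The loop.}
On the rectangle $\mc R=[0,1/2]\times I$, let $\zeta$ be a large positive multiple of $\sigma+it$, translated to vanish at the center. The disk $\{|\zeta|\le r_1\}$ and the support of $\nu$ then lie in the interior of $\mc R$. Define $\mc E\to\mc B$ to be $\mc E_\zeta$ over $\mc R$ and the pullback of $E$ elsewhere.

Choose a $1$-form $\lambda$ on $\mc R$ such that $d\lambda=\nu$, such that $\lambda=\chi_1dt$ near the side $\sigma=1/2$, and such that $\lambda=0$ near the other three sides. This is possible because $\int\nu=\int\chi_1dt$. After subtracting an exact form, $\lambda$ also vanishes near $\{|\zeta|\le r_0\}$. Define a closed form on $\mc X=\PP(\mc E)$ by
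\[
\Omega=\begin{cases}
dd^c\Xi-\nu+d(\chi\lambda)&\text{over }\mc R,\\
\Omega_0&\text{for }\sigma\in[0,1/2],\ t\notin I,\\
\Omega_0+d(G_\sigma dt)&\text{for }\sigma\in[1/2,1].
\end{cases}
\]
Here $d$ includes the $\sigma$ direction. The pieces fit together smoothly, since $\Omega_0$ is the pullback of $dd^c\Psi$ over $I$.

Where a $2$-form $\Omega'$ on $\mc X$ is nondegenerate on the slices, define its {\em curvature\/} $\kappa$ by
\[
(\Omega')^{d+1}=(d+1)\,\kappa\,(\Omega')^d\wedge d\sigma\wedge dt.
\]
Equivalently, $\kappa$ is the value of $\Omega'$ on the lifts of $\partial_\sigma$ and $\partial_t$ that are $\Omega'$-orthogonal to the slices. In particular $k(z)=\int_z\kappa\,dt$.

Let $\mc X_1$ be the closure of the set of points over $\mc R$ where $|\zeta|\le r_0$ or $[s]\in O$. On $\mc X_1$ we have $\Omega=dd^c\Xi$, which is semipositive on the complex manifold $\mc X|_{\mc R}$. On the closure of $\mc X\setminus\mc X_1$, the form $\Omega$ restricts to the K\"ahler form $dd^c\Psi$ on the slices. On the part of this set over $\mc R$, equation \eqref{eqn:split} gives $\Omega=dd^c\Psi+d\chi\wedge\lambda+\chi\nu$, so $\kappa\,d\sigma\wedge dt=\chi\nu\ge0$. On the other two pieces of $\mc X$ the curvature is $0$ and $\partial_\sigma G_\sigma$ respectively.

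{\em Step 3: Making the slices K\"ahler.}
On each slice, $\Omega$ is the semipositive form given by the potential $\Xi$ or $\Psi$. Choose a Hermitian metric on $\mc E$. Let $\vartheta$ be a $1$-form on $\mc X$ which restricts on each slice to $d^c$ of the difference between $\log|\cdot|^2$ and this potential. For large $C'$, the form $\Omega'=\Omega+d\vartheta+C'\theta$ is K\"ahler on the slices. Hence so is
\[
\Omega^x=(1-x)\Omega+x\Omega',\qquad 0<x\le1.
\]
For large $C''$, the form $\Omega'+C''d\sigma\wedge dt$ tames the complex structure of $\mc X|_{\mc R}$. On $\mc X_1$ the same is then true of $\Omega^x+xC''d\sigma\wedge dt$, so its top power is positive. Thus $\Omega^x$ has curvature greater than $-xC''$ on $\mc X_1$.

Outside $\mc X_1$, the curvature of $\Omega^x$ converges uniformly to that of $\Omega$ as $x\to0$. For $\sigma\in[1/2,1]$, closed orbits of $\Omega^x$ subconverge to closed orbits of $\Omega$. So for small $x$, every closed orbit of $\Omega^x$ has $k(z)>-\eta$. Equivalently, every closed orbit of $\Omega^x+\eta\,d\sigma\wedge dt$ has $k(z)>0$.

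{\em Step 4: The characteristic number.}
Let $\Delta$ be the class associated to $\Omega$ by \eqref{eqn:Delta}. It vanishes on the tori $T_b$ by Lemma~\ref{lem:basic}(c). The form $\theta$ vanishes on $T$ and on each $T_b$, and $d\sigma\wedge dt$ vanishes on each $T_b$. So Proposition~\ref{prop:minmax} applies to $\Omega^x+\eta\,d\sigma\wedge dt$, and gives
\[
\langle\Delta,T\rangle+\eta\ge0.
\]

To compute $\langle\Delta,T\rangle$, choose a nowhere zero section $s(t)$ of $E$ over the zero section of $\mc J$. As $N\ge2$, we can take it to be constant on $I$ with $s(x_0)=0$. With $w=0$ over $\mc R$, it defines a nowhere zero section of $\mc E|_T$. This gives a lift of $T$ to $\mc X$ on which $h$ vanishes. Over $\mc R$ the lift lies in $\mc X_1$ and maps to a single point of $\PP(E_*\oplus\C)$, so $\Omega$ vanishes on it there. The integral of $\Omega$ over the lift is therefore $\int(G_1-G_{1/2})\,dt=-\varrho$.

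The map $\mc E|_T\to E|_T$, $(s,w)\mapsto s$, is invertible except at $\zeta=0$, where its determinant has a simple holomorphic zero. Since $E|_T$ is pulled back from a circle, $\langle c_1(\mc E),T\rangle=-1$. By \eqref{eqn:Delta}, $\langle\Delta,T\rangle=1/N-\varrho$.
\end{proof}

\section{Proofs of theorems}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:quant}.]
Normalize $A=1$, and suppose that the conclusion fails. Let $I$ and $D$ be as in the definition of admissibility; we may take $I$ to be closed. Choose $\varrho$ with
\[
1/N<\varrho<\min(a,\delta l).
\]
In \S\ref{sec:pencil} we can then take $D'$ in the interior of $D$, take $\chi$ supported in the set of divisors meeting $D$, and take $0\le\chi_1\le\delta$. These choices do not depend on $\epsilon$, and they give
\[
(\chi_1\chi)(\bx)\le\delta\sum_{x\in\bx}H(t,x)\qquad\text{for all }t\text{ and all }\bx\in M_t.
\]

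Let $G_\sigma$ run along the segment from $\chi_1\chi$ to $\delta\widehat H$, and then along the segment from $\delta\widehat H$ to $0$. Use a smooth monotone parametrization which is independent of $\epsilon$ and stationary near the ends of each segment. On the first segment, $\partial_\sigma G_\sigma\ge-o(1)$ everywhere as $\epsilon\to0$, by the last inequality and Lemma~\ref{lem:basic}(b). On the second segment, $\Omega_0+d(G_\sigma dt)$ is one of the forms $\Omega_\tau$ with $\tau\in[0,\delta]$, by \eqref{eqn:ham}. So $\int_z\partial_\sigma G_\sigma\,dt=o(1)$ on its closed orbits, by Proposition~\ref{prop:orbits}.

Given $\eta>0$, Lemma~\ref{lem:pencil} therefore applies for small $\epsilon$, and yields $\varrho\le1/N+\eta$. For small $\eta$ this contradicts the choice of $\varrho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closing}.]
Given $\phi$ and $\mc U$, choose a $(\mc U,a,l)$-admissible $H$ with compact support in $(0,1)\times\mc U$. Since $A^{-1}[\omega_\phi]$ evaluates to $1$ on a fiber, rationality implies that $NA^{-1}[\omega_\phi]$ is integral for arbitrarily large integers $N$. So for every $\delta>0$, Theorem~\ref{thm:quant} provides $\tau\in[0,\delta]$ such that $\phi_{\tau H}$ has a periodic point in $\mc U$. The isotopy $\varphi_t^\tau$ is supported in $\mc U$, and it converges to the identity in $C^\infty$ as $\delta\to0$.
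\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} L. Ahlfors and L. Bers, {\em Riemann's mapping theorem for variable metrics\/}, Ann. of Math. {\bf 72} (1960).

\bibitem{ai} M. Asaoka and K. Irie, {\em A $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces\/}, Geom. Funct. Anal. {\bf 26} (2016).

\bibitem{as} M. Atiyah and I. Singer, {\em The index of elliptic operators IV\/}, Ann. of Math. {\bf 93} (1971).

\bibitem{cz} C. Conley and E. Zehnder, {\em The Birkhoff-Lewis fixed point theorem and a conjecture of V. I. Arnold\/}, Invent. Math. {\bf 73} (1983).

\bibitem{cppz} D. Cristofaro-Gardiner, D. Pomerleano, R. Prasad, and B. Zhang, {\em A note on the existence of $U$-cyclic elements in periodic Floer homology\/}, arXiv:2110.13844.

\bibitem{cpz} D. Cristofaro-Gardiner, R. Prasad, and B. Zhang, {\em Periodic Floer homology and the smooth closing lemma for area-preserving surface diffeomorphisms\/}, arXiv:2110.02925.

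\bibitem{edtmair} O. Edtmair, {\em An elementary alternative to PFH spectral invariants\/}, arXiv:2207.12553.

\bibitem{eh} O. Edtmair and M. Hutchings, {\em PFH spectral invariants and $C^\infty$ closing lemmas\/}, arXiv:2110.02463.

\bibitem{fortune} B. Fortune, {\em A symplectic fixed point theorem for $\C P^n$\/}, Invent. Math. {\bf 81} (1985).

\bibitem{givental} A. Givental, {\em Nonlinear generalization of the Maslov index\/}, Adv. Soviet Math. {\bf 1} (1990).

\bibitem{survey} M. Hutchings, {\em Elementary spectral invariants and three-dimensional Reeb dynamics\/}, arXiv:2605.12958.

\bibitem{irie} K. Irie, {\em Dense existence of periodic Reeb orbits and ECH spectral invariants\/}, J. Mod. Dyn. {\bf 9} (2015).

\bibitem{lt} Y.-J. Lee and C. H. Taubes, {\em Periodic Floer homology and Seiberg-Witten-Floer cohomology\/}, J. Symplectic Geom. {\bf 10} (2012).

\bibitem{mss} C. Y. Mak, S. Seyfaddini, and I. Smith, {\em Orbifold Floer spectral invariants, symmetric product links and Weyl laws\/}, arXiv:2512.00454.

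\bibitem{oh} Y.-G. Oh, {\em A symplectic fixed point theorem on $T^{2n}\times\C P^k$\/}, Math. Z. {\bf 203} (1990).

\bibitem{perutz} T. Perutz, {\em A remark on K\"ahler forms on symmetric products of Riemann surfaces\/}, arXiv:math/0501547.

\bibitem{polterovich} L. Polterovich, {\em Hamiltonian loops and Arnold's principle\/}, Amer. Math. Soc. Transl. Ser. 2, {\bf 180} (1997).

\bibitem{salamon} D. Salamon, {\em Seiberg-Witten invariants of mapping tori, symplectic fixed points, and Lefschetz numbers\/}, Turkish J. Math. {\bf 23} (1999).

\bibitem{seidel} P. Seidel, {\em $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings\/}, Geom. Funct. Anal. {\bf 7} (1997).

\bibitem{viterbo} C. Viterbo, {\em Symplectic topology as the geometry of generating functions\/}, Math. Ann. {\bf 292} (1992).

\bibitem{wn} D. Witt Nystr\"om, {\em Canonical growth conditions associated to ample line bundles\/}, Duke Math. J. {\bf 167} (2018).

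\end{thebibliography}

\end{document}
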